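\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\WW}{\mathcal W}
\newcommand{\MM}{\mathfrak M}
\newcommand{\h}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Invariant PDEs of type $\mathsf F_4$ and the 7-ball]{Invariant second order PDEs of type $\mathsf F_4$ are automorphic forms on the complex 7-ball}
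\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all invariant second order PDEs on the adjoint variety of $\mathsf F_4$. They are the homogeneous elements of the ring of $\Sp_6$-invariants of the Lagrangian Grassmannian $\LGr(7,14)$. We prove that this ring is the full ring of automorphic forms on the complex $7$-ball for the Gaussian lattice with diagram $\mathsf Y_{322}$, the weight being twice the degree. Thus $\LGr(7,14)/\!\!/\Sp_6$ is a Baily--Borel compactification. This gives the modular interpretation of that ball quotient which Heckman noted to be lacking. The period map consists of the invariant solutions of the heat equations on the Lagrangian Grassmannian. In types $\mathsf E_6,\mathsf E_7,\mathsf E_8$ the same linear system gives a complete set of local second order differential invariants.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} adjoint variety, Lagrangian Grassmannian, second order PDEs, invariant theory, ball quotient, period map

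\smallskip\noindent\textbf{MSC 2020:} 58J70, 14L24, 14D07, 11F55, 32N15

\section{Introduction}

\subsection{Starting point}
The adjoint variety of a complex simple Lie group $G$ is a compact homogeneous contact manifold. Alekseevsky, Gutt, Manno and Moreno \cite{AGMM} set out to classify the $G$-invariant scalar second order PDEs on it. They showed that these equations are, up to scale, the homogeneous elements of a graded ring $R$ of invariants of a Lagrangian Grassmannian. They computed $R$ in types $\mathsf A$ and $\mathsf G_2$, and found its lowest degree in types $\mathsf B$, $\mathsf D$, $\mathsf E$ and $\mathsf F$. For $\mathsf F_4$, a computer calculation gave $R_1=R_2=R_3=0$ and $\dim R_4=1$. They also discussed an equation of degree $16$ due to The \cite{The}. Here we determine the whole ring in type $\mathsf F_4$.

\subsection{Context}
A few moduli spaces are known to be arithmetic quotients of complex balls. Examples are cubic surfaces in dimension four \cite{ACT} and plane quartics in dimension six \cite{Ko}. Kond\=o's quotient for plane quartics occurs as the mirror divisor of a seven-dimensional ball quotient, found by Allcock and attached to the diagram $\mathsf Y_{322}$. Heckman \cite[\S9]{He} singled out the latter as a simpler analogue of the ball quotient in Allcock's monstrous proposal, and observed that a modular interpretation of it was missing.

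Lagrangian Grassmannians have been linked to period domains before. In type $\mathsf E_6$, the space $\Proj R$ is O'Grady's moduli space of double EPW sextics \cite{OG}. Engel \cite{En} has recently sketched a birational period map from a quotient of $\LGr(6,12)$ to an Eisenstein $12$-ball quotient. In his example, as in ours, the Pl\"ucker bundle is the square of the Hodge bundle and automorphic forms pull back to invariants. He bounds the degree by comparing volumes. Our argument is different and gives an isomorphism of rings.

\subsection{A first look at the results}
To a Hessian matrix $(u_{ij})$ in seven variables we attach a quadratic polynomial $q$ on the space of symmetric $3\times 3$ matrices $x$. The integrals
\[
\int(\det x+q(x))^{-11/4}\,dx
\]
over vanishing cycles span an eight-dimensional space. We show that they uniformize the space of $\mathsf F_4$-orbits of $2$-jets by the $7$-ball, and that the invariant PDEs are exactly the automorphic forms in these integrals. The's equation is the mirror divisor.

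\subsection{Plan of the paper}
Section \ref{s:main} states the results. Section \ref{s:pre} collects the material we quote and studies the heat system in all four exceptional types. Section \ref{s:proof} proves the main theorem. Section \ref{s:disc} draws consequences, and Section \ref{s:pde} writes down the equations.

\section{Description of main results and methods}\label{s:main}

\subsection{Basic constructions and results}
Let $G$ be of type $\mathsf F_4,\mathsf E_6,\mathsf E_7$ or $\mathsf E_8$, and put $a=1,2,4$ or $8$ accordingly. The contact hyperplane $V$ at a point of the adjoint variety is a symplectic space of dimension $2n$, with $n=3a+4$. Let $H\subset\Sp(V)$ be the semisimple part of the linear isotropy group, with Lie algebra $\h$. Put $\LL=\LGr(V)$. A hat over a projective variety denotes its cone, and we remove the vertex from $\hat\LL\subset\bigwedge^nV$. Set
\[
R=\bigoplus_{d\ge0}R_d,\qquad R_d=H^0(\LL,\OO(d))^H .
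\]
By \cite[Proposition 1]{AGMM}, the invariant PDEs of degree $d$ are the points of $\PP R_d$.

Let $Y\subset\PP V$ be the subadjoint variety, that is, the closed $H$-orbit. For $L\in\LL$ let $Z_L$ be the scheme $\PP L\cap Y$. The set $\E=\{L: Z_L\neq\emptyset\}$ is an irreducible hypersurface of degree $\deg Y$ \cite[\S5.2]{AGMM}. It is The's equation. We write $\Delta$ for its defining section and $\LL^\circ=\LL\setminus\E$. In type $\mathsf F_4$,
\[
H=\Sp_6,\qquad V=\textstyle\bigwedge^3_0\C^6,\qquad Y=\LGr(3,6),\qquad \Delta\in R_{16}.
\]

Let $\mathsf Y_{pqr}$ be the tree with one triple node and arms of $p$, $q$ and $r$ further nodes, coloured alternately black and white. Its Gaussian lattice is the free $\Z[i]$-module on the nodes with the following Hermitian form. Each node has norm $2$, a black node has product $1+i$ with an adjacent white node, and non-adjacent nodes are orthogonal. Let $\Lambda$ be the lattice of $\mathsf Y_{322}$, which has signature $(7,1)$. Put
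\[
\Gamma=\Aut\Lambda,\qquad \hat\B=\{z\in\Lambda_\C:\ip zz<0\},\qquad \B=\hat\B/\C^* .
\]
A \emph{root} is a lattice vector of norm $2$. Its orthogonal complement in $\B$ is a \emph{mirror}, and $\B^\circ$ is the complement of all mirrors. The space $M_k(\Gamma)$ of automorphic forms of weight $k$ consists of the $\Gamma$-invariant holomorphic functions on $\hat\B$ that are homogeneous of degree $-k$. It vanishes unless $4\mid k$. Put $M(\Gamma)=\bigoplus M_k(\Gamma)$.

\begin{theorem}\label{t:main}
Let $G$ be of type $\mathsf F_4$. There is a multivalued holomorphic map $z:\hat\LL^\circ\to\hat\B$, with monodromy in $\Gamma$, which is $H$-invariant and homogeneous of degree $-1/2$ and has the following properties.
\begin{enumerate}
\item Pull-back by $z$ is a ring isomorphism $M(\Gamma)\to R$, taking $M_{2d}(\Gamma)$ onto $R_d$.
\item It identifies $\LGr(7,14)/\!\!/\Sp_6$ with the Baily--Borel compactification of $\B/\Gamma$, and the orbit space $\LL^\circ/H$ with $\B^\circ/\Gamma$.
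\item The invariant $\Delta$ corresponds to a form of weight $32$ whose divisor is four times the sum of the mirrors.
\end{enumerate}
\end{theorem}

So $\B^\circ/\Gamma$ is the moduli space of Lagrangian subspaces $\PP^6\subset\PP^{13}$ that miss $\LGr(3,6)$.

\subsection{Further constructions and additional results}\label{ss:system}
Choose symplectic coordinates $x_j,\xi_j$ on $V$, with $0\le j<n$. A quadratic form $Q=\sum_{i\le j}q_{ij}x_ix_j$ gives the Lagrangian $L_Q=\{\xi=-dQ\}$. These forms make up a chart $\QQ\subset\LL$. Over it, $\hat\LL=\C^*\times\QQ$, where the coordinate $s\in\C^*$ is the Pl\"ucker coordinate $dx_0\wedge\dots\wedge dx_{n-1}$. Write $\partial_{ij}=\partial_{ji}=\partial/\partial q_{ij}$. The \emph{invariant heat system}, for a local holomorphic function $z$ on $\hat\LL$, is
\begin{equation}\label{e:heat}
z\text{ is homogeneous of degree }-\tfrac12,\qquad \h\cdot z=0,\qquad (\partial_{ij}\partial_{kl}-\partial_{ik}\partial_{jl})z=0 .
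\end{equation}
It does not depend on the chart, as we recall in Subsection \ref{ss:heat}.

\begin{theorem}\label{t:heat}
In types $\mathsf F_4,\mathsf E_6,\mathsf E_7,\mathsf E_8$, the solutions of \eqref{e:heat} on $\hat\LL^\circ$ form a local system of rank $8$, $22$, $142$, $6554$ respectively. The group $H$ has finite stabilizers on $\LL^\circ$. The map given by a basis of solutions has constant rank $\dim\hat\LL-\dim H$, so its local fibres are the $H$-orbits.
\end{theorem}

In type $\mathsf F_4$ this map is the map $z$ of Theorem \ref{t:main}.

\section{Prerequisites}\label{s:pre}

\subsection{The subadjoint variety in coordinates}\label{ss:coord}
Let $J$ be the complexified Jordan algebra of Hermitian $3\times3$ matrices over the real division algebra of dimension $a$. It has a trace form $(\,,)$, a cubic norm $N$ and an adjoint $x\mapsto x^\#$, with $dN_x=(x^\#,\cdot)$ and $(x^\#)^\#=N(x)x$. For $a=1$ these are the symmetric matrices, the determinant and the adjugate.

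We use the following standard facts \cite{LM,BK}. One can write $V=\{(x_0,x,\xi,\xi_0)\}=\C\oplus J\oplus J\oplus\C$ so that $\hat Y$ is the closure of the graph of $d(N(x)/x_0)$. Under $\mathfrak{sp}(V)=S^2V^*$, the algebra $\h$ is the space of quadrics containing $\hat Y$. These quadrics generate the ideal of $\hat Y$, and $\C[\hat Y]$ is a Cohen--Macaulay domain of dimension $n$. The components of
\begin{equation}\label{e:quadrics}
x_0\xi-x^\#,\qquad \xi^\#+\xi_0x
\end{equation}
generate $\h$ as a Lie algebra. For $a=1$ the remaining quadrics are the entries of $x\xi+x_0\xi_0I$.

From now on $\QQ$ is the chart attached to these coordinates. Put
\[
f_Q(x)=N(x)+Q(1,x).
\]
By Euler's identity, the part of $Z_{L_Q}$ with $x_0\ne0$ is the singular scheme of $\{f_Q=0\}\subset J$.

\subsection{The heat system}\label{ss:heat}
Let $\WW$ be the algebra of polynomial differential operators in $x_0,\dots,x_{n-1}$, filtered by total degree. Identify $\gr\WW$ with $\C[V]$ by letting $\xi_j$ be the symbol of $-\partial/\partial x_j$. The space $L_Q^\perp$ of linear forms vanishing on $L_Q$ then annihilates $e^Q$.

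Symmetric ordering turns a quadric $\alpha\in\mathfrak{sp}(V)$ into an operator $\hat\alpha\in\WW$. Let $D_\alpha$ be the first order operator in $Q$ by which $\alpha$ acts on functions of the form $s^{-1/2}\zeta(Q)$. Up to an overall sign convention,
\begin{equation}\label{e:gauss}
D_\alpha e^Q=\hat\alpha\, e^Q .
\end{equation}
This is the classical transformation law of Gaussians in the oscillator representation \cite{KV}. It can be checked directly for $\alpha=x_ix_j$, $x_i\xi_j$ and $\xi_i\xi_j$.

Let $\DD$ be the sheaf of differential operators on $\QQ$. Since $\partial_{ij}e^Q=x_ix_je^Q$, we have $\DD e^Q=\OO[x_0,x]^{\rm ev}e^Q$, where ``ev'' denotes even polynomials. The annihilator of $e^Q$ is generated by the second order operators in \eqref{e:heat}, since these are the equations of a Veronese variety. The operators $\hat\alpha$ commute with $\DD$, so by \eqref{e:gauss} this annihilator is stable under commutators with the $D_\alpha$. Hence the heat equations are $\Sp(V)$-invariant, and \eqref{e:heat} is defined on all of $\hat\LL$. By \eqref{e:gauss} again, its $\DD$-module is
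\begin{equation}\label{e:module}
\mathcal S=\DD e^Q\big/\,\hat\h(\DD e^Q).
\end{equation}

\begin{lemma}\label{l:char}
The characteristic variety of $\mathcal S$ lies in the union of the zero section and the irreducible variety $C=\{(L,v^2):0\ne v\in L\cap\hat Y\}\subset T^*\LL$. Its multiplicity along $C$ is at most one.
\end{lemma}
\begin{proof}
The symbols of the equations define the scheme $\{(L,v):v\in L\cap \hat Y\}/\pm1$. Away from $v=0$ this is smooth and irreducible, being a bundle of Lagrangian Grassmannians over $(\hat Y\setminus0)/\pm1$.
\end{proof}

The function in the next lemma is known from work on Fourier transforms and topological strings; compare \cite{EKP,GNP}.

\begin{lemma}\label{l:psi}
The formal transposes of the operators in $\hat\h$ annihilate $\psi=x_0^{-1-a/2}\exp(N(x)/x_0)$.
\end{lemma}
\begin{proof}
It suffices to treat the generators \eqref{e:quadrics}. Their transposes are $x_0\partial-x^\#$ and $\partial^\#+x\,\partial/\partial x_0$, where $\partial$ is the gradient on $J$. The first visibly kills $\psi$. Differentiation gives $\partial^\#N=(1+a/2)x$. Therefore
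\[
\partial^\#\psi=\Big(\frac{N(x)}{x_0^2}+\frac{1+a/2}{x_0}\Big)x\,\psi=-x\,\frac{\partial\psi}{\partial x_0}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:heat}]
By Lemma \ref{l:char}, $\mathcal S$ is a vector bundle with flat connection on $\LL^\circ$. Put $\mathcal N=\WW/\hat\h\WW$. By \eqref{e:module}, the fibre of $\mathcal S$ at $L$ is the even part of $\mathcal N/\mathcal NL^\perp$.

Lemma \ref{l:psi} shows that $\mathcal N\ne0$. The module $\gr\mathcal N$ is a quotient of the $n$-dimensional domain $\C[\hat Y]$, so Bernstein's inequality gives $\gr\mathcal N=\C[\hat Y]$. If $L\in\LL^\circ$, then $\C[\hat Y]$ is free over the symmetric algebra of $L^\perp$, because it is Cohen--Macaulay. Hence so is $\mathcal N$, and
\[
\gr(\mathcal N/\mathcal NL^\perp)=\C[\hat Y\cap L].
\]
The Hilbert series $\sum h_kt^k$ of this algebra is $(1-t)^n$ times that of $\C[\hat Y]$. Weyl's dimension formula gives the following even coefficients.
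\[
\begin{array}{c|c|c|c|c}
 &\mathsf F_4&\mathsf E_6&\mathsf E_7&\mathsf E_8\\\hline
h_0,h_2,\dots&1,7&1,20,1&1,70,70,1&1,273,3003,3003,273,1
\end{array}
\]
Their sums are the stated ranks.

In each case $h_2=\binom{n+1}2-\dim\h$. So the restriction $\h\to S^2L^*=T_L\LL$, which is the infinitesimal action, is injective. The $1$-jets of solutions at a point form a space of dimension $h_0+h_2=\dim\hat\LL-\dim H$. By homogeneity, the $1$-jet of a solution on $\hat\LL$ is determined by its differential. This gives the rank of the map.
\end{proof}

\subsection{Gaussian lattices and automorphic forms}\label{ss:lattice}
Put $\varpi=1+i$. If all products in a lattice are divisible by $\varpi$, each root $r$ gives an automorphism $s_r$ of order four, the \emph{tetraflection}, which multiplies $r$ by $i$ and fixes $r^\perp$. Two roots $r,r'$ with $|\ip r{r'}|^2=2$ span the Gaussian lattice $D_4$. It satisfies $D_4=\varpi D_4^*$, and the finite group $\langle s_r,s_{r'}\rangle$ is transitive on its roots up to units \cite[\S2]{Ba}.

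Let $K\subset\Lambda$ be the lattice of the subdiagram $\mathsf E_7=\mathsf Y_{321}$. It has signature $(6,1)$. The Gram matrices of $K$ and $\Lambda$ both have determinant $-16$.

\begin{lemma}\label{l:glue}
Let $\delta$ be a vector of norm $2$ orthogonal to $K$. There is at most one overlattice $\Lambda'$ of $\Lambda_0=\Z[i]\delta\oplus K$ in which all products are divisible by $\varpi$ and $\ip{\Lambda'}\delta\not\subset2\Z[i]$. Such a lattice satisfies $\Lambda'\cap\delta^\perp=K$ and is isomorphic to $\Lambda$.
\end{lemma}
\begin{proof}
We have $\Lambda'\subset\varpi\Lambda_0^*$. By the determinants, $\varpi\Lambda_0^*/\Lambda_0$ is a product of two groups of order two, one from $\delta$ and one from $K$. The vector $\delta/\varpi$ has norm $1$, so it is not in $\Lambda'$. The last hypothesis then forces $\Lambda'/\Lambda_0$ to be the diagonal.

Since $\det\Lambda=-16$, we have $\Lambda=\varpi\Lambda^*$. Let $e$ be the node of $\mathsf Y_{322}$ outside $\mathsf E_7$, and $e^*$ its dual basis vector. Then $\varpi e^*\in\Lambda$ is orthogonal to $K$, has norm $2\det K/\det\Lambda=2$, and has product $\varpi$ with $e$. So $\Lambda$ is such an overlattice.
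\end{proof}

Define $\Gamma_K$, $\B_K$, $\B_K^\circ$ and $M(\Gamma_K)$ for $K$ as we did for $\Lambda$. By Baily--Borel \cite{BB}, the ring $M(\Gamma)$ is normal and finitely generated, and $\Proj M(\Gamma)$ is the union of $\B/\Gamma$ and finitely many cusps. The same holds for $K$.

\subsection{Plane quartics}\label{ss:kondo}
For a smooth ternary quartic $F$, let $\Pi(F)$ be the period vector of the $2$-form $\operatorname{Res}\Omega_{\PP^3}/(w^4-F)$ on the K3 surface $w^4=F$. It is multivalued, $\mathrm{SL}_3$-invariant and homogeneous of degree $-3/4$. We quote the following from Kond\=o \cite{Ko}. See \cite{Ar,Lo} for the extension of the period map and \cite{He,HR} for this form of the lattice.
\begin{enumerate}
\item[(K1)] $\Pi(F)$ lies in $K_\C$, and its norm is a negative constant times $\int_{\PP^2}|F|^{-3/2}$. It induces an isomorphism of the moduli space of smooth quartics onto $\B_K^\circ/\Gamma_K$. In particular, its seven components are linearly independent and its monodromy group is $\Gamma_K$.
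\item[(K2)] The roots of $K$ form two $\Gamma_K$-orbits. The \emph{nodal} roots have $\ip rK=\varpi\Z[i]$, and the \emph{hyperelliptic} roots have $\ip rK=2\Z[i]$.
\item[(K3)] The period map to $\B_K/\Gamma_K$ extends to quartics with one node. It also extends to the hyperelliptic limits at $t=0$ of families $c^2+tF_0$, with $c$ a smooth conic and $F_0$ general. These two loci map dominantly to the two components of the mirror divisor. The monodromy around the first locus is a tetraflection in a nodal root.
\end{enumerate}
The nodes of $\mathsf E_7$ are nodal roots, so the nodal roots generate $K$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Strategy}
From now on $G$ has type $\mathsf F_4$, so $\dim\LL=28$. Let $\Sol$ be the eight-dimensional space of solutions of \eqref{e:heat} near a base point. Let $z:\hat\LL^\circ\to\Sol^*$ be the multivalued evaluation map and $\Gamma_0$ its monodromy group.

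The space $\hat\LL$ is simply connected and $\hat\E$ is irreducible. Hence $\Gamma_0$ is generated by the conjugates of the local monodromy around $\hat\E$. By homogeneity, $-1\in\Gamma_0$.

We first show that the solutions are period integrals, which gives an invariant lattice. We then show that $z$ restricts to Kond\=o's period map on $\E$. The global statements follow from the ampleness of $\E$. No classification of semistable Lagrangians is needed.

\subsection{The divisor $\E$ and plane quartics}\label{ss:E}
Put $y=(1,0,0,0)\in\hat Y$ and $\LL_y=\{L\ni y\}\cong\LGr(6,12)$, so that $\E=H\cdot\LL_y$. A self-adjoint map $B:J\to J$ gives a Lagrangian and a ternary quartic,
\[
L_B=\{(x_0,B\xi,\xi,0)\},\qquad F_B(v)=(B(vv^t),vv^t).
\]
The $L_B$ form a chart of $\LL_y$. When working in it, we write $s$ for the Pl\"ucker coordinate belonging to $(x_0,\xi)$.

The stabilizer of $[y]$ in $H$ is $P=\mathrm{GL}_3\ltimes J$. It acts on this chart as follows.
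\begin{itemize}
\item An element $b\in J$ adds a fixed multiple of $(b,\xi^\#)$ to the quadratic form $(B\xi,\xi)$, and preserves $s$. These are exactly the changes of $B$ that preserve $F_B$.
\item The group $\mathrm{SL}_3$ acts on $F_B$ by substitution, and preserves $s$.
\item The centre acts on $V$ with weights $(3,1,-1,-3)$, hence by $(s,B)\mapsto(\tau^{-3}s,\tau^2B)$.
\end{itemize}
Thus $P$-orbits in the chart correspond to projective equivalence classes of quartics.

Let $D_n\subset\LL_y$ be the closure of the locus where $F_B$ is singular. Let $D_h$ be the complement of the chart. Both are irreducible divisors. A general point of $D_h$ is the limit at $t=0$ of $L_{B_t}$, where
\begin{equation}\label{e:Bt}
B_t=B_0+t^{-1}k\otimes k,\qquad F_{B_t}=F_0+t^{-1}c^2,\qquad c(v)=v^tkv .
\end{equation}
Here $B_0$ and $k\in J$ are general. The Pl\"ucker vectors with $s=t$ have a nonzero limit, because $k\otimes k$ has rank one.

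\begin{lemma}\label{l:strata}
Let $L$ be (a) a point $L_B$ with $F_B$ smooth, (b) a general point of $D_n$, or (c) a general point of $D_h$. Then a general $H$-translate of $L$ is a point $L_Q$ with $Z_{L_Q}\subset\{x_0\ne0\}$, and the singularities of $\{f_Q=0\}$ are respectively $\mathsf A_1$, $2\mathsf A_1$ or $\mathsf A_2$. Near $L$, the divisor $\E$ is respectively smooth, a union of two transversal smooth branches, or the product of an ordinary cusp and a manifold. In case (a) the stabilizer of $L$ is finite.
\end{lemma}
\begin{proof}
The tangent space of $\hat Y$ at $y$ is $\{\xi=\xi_0=0\}$. So $y$ is a reduced point of $Z_L$ exactly when $L\notin D_h$. A vector $(x_0,x,\xi,0)$ lies in $\hat Y$ if and only if
\[
\xi^\#=0,\qquad x\xi=0,\qquad x^\#=x_0\xi .
\]
For $\xi\neq0$ the first two equations say that $\xi=vv^t$ and $xv=0$, and the third then determines $x_0$. On $L_B$ we have $xv=\frac14\nabla F_B(v)$. Hence the points of $Z_{L_B}$ other than $y$ correspond to the singular points of $F_B$.

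In case (a), $Z_L$ is therefore the reduced point $y$, and the stabilizer of $L$ lies in $P$. Its image in $\mathrm{GL}_3$ is finite since $F_B$ is smooth, and $J$ acts freely. So the stabilizer is finite.

In case (c), $L=\{(x_0,B_0\xi+\tau k,\xi,0):(k,\xi)=0,\ \tau\in\C\}$. A point of $Z_L$ with $\xi=0$ is $y$, since $k^\#\ne0$. A point with $\xi=vv^t\ne0$ would satisfy $c(v)=0$ and $\nabla F_0(v)\in\C\nabla c(v)$. This is impossible, as $F_0=0$ meets the conic transversally. Moreover $L=L_Q$, where $Q$ is a form in $x$ alone with kernel $\C k$. Since $N(k)\ne0$, the singularity of $f_Q$ at $0$ is $\mathsf A_2$. So $Z_L$ has length two.

In case (b), $Z_L$ has two points. The variety $H\cdot D_n$ is irreducible of dimension $26$. The Lagrangians with $Z_L$ non-reduced form the irreducible variety $H\cdot D_h$, of dimension at most $26$, whose general member has only one point in $Z_L$. So $H\cdot D_n\not\subset H\cdot D_h$, and both points are reduced.

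Every $L_B$ can be moved into $\QQ$, since a suitable $b\in J$ makes $B$ invertible. In all three cases, then, a general translate lies in $\QQ$ and has $Z_L\subset\{x_0\ne0\}$. The singularity types are determined by the lengths of $Z_L$ at its points. Finally, adding affine functions to $f_Q$ deforms $\mathsf A_1$, $2\mathsf A_1$ and $\mathsf A_2$ versally, and $\E$ is locally the discriminant.
\end{proof}

We call the $H$-translates of the points (a), (b), (c) \emph{good}. The remaining points of $\LL_y$ lie in a closed subset of codimension at least two. Hence the remaining points of $\E$ lie in a closed subset of codimension at least three in $\LL$.

\subsection{Periods and the invariant lattice}
For $Q\in\QQ\setminus\E$, consider the smooth affine sixfold
\[
S_Q=\{w^4+f_Q(x)=0\}\subset\C\times J ,
\]
with the automorphism $\sigma:w\mapsto iw$. The form $w^{-3}dx$ is regular on it. For a compact $6$-cycle $\gamma$, transported to nearby $Q$, put
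\[
p_\gamma=\partial_{00}^2\int_\gamma w^{-3}dx .
\]
This depends only on the component of $\gamma$ in the $i$-eigenspace $E$ of $\sigma$ on $H_6(S_Q,\C)$.

\begin{lemma}\label{l:period}
The function $s^{-1/2}p_\gamma$ solves \eqref{e:heat}.
\end{lemma}
\begin{proof}
Since $\sigma$ fixes $\{w=0\}$ pointwise, the Gysin sequence shows that a class in $E$ is represented by a cycle avoiding $w=0$. For such a cycle, $p_\gamma$ is a constant multiple of $\int_\gamma w^{-11}dx$.

Put $\Phi=N(x)/x_0+Q$. Let $g\in x_0^{-3/2}\C[x_0^{\pm1},x]$ be homogeneous of degree $k\in-\frac32+2\Z$. With $\nu=(k+7)/2$, define
\[
I(ge^\Phi)=(\nu-1)!\int_\gamma g(1,x)\,w^{-4\nu}dx ,
\]
where the factorial denotes the gamma function. Extend $I$ linearly. It commutes with every $\partial_{ij}$.

It also kills derivatives. Indeed, let $g$ have degree $k+1$ and put $g_1=g\,(-\Phi)^{-\nu}$. Then
\[
I\Big(\frac{\partial}{\partial x_j}(ge^\Phi)\Big)=(\nu-1)!\int_\gamma\frac{\partial g_1}{\partial x_j}\Big|_{x_0=1}dx .
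\]
For $j\ge1$ this vanishes by Stokes' theorem. The function $g_1$ is homogeneous of degree $-6$, so on $x_0=1$ we have $\partial g_1/\partial x_0=-\sum_{j\ge1}\partial(x_jg_1)/\partial x_j$. Thus it vanishes for $j=0$ too.

So $\varphi\mapsto I(\psi\varphi)$ is a $\DD$-linear map $\DD e^Q\to\OO$. By integration by parts and Lemma \ref{l:psi}, it factors through $\mathcal S$. It sends $e^Q$ to a nonzero constant times $p_\gamma$.
\end{proof}

\begin{proposition}\label{p:lattice}
The space $\Sol^*$ carries a nondegenerate $\Gamma_0$-invariant Hermitian form and a $\Gamma_0$-invariant Gaussian lattice $\Lambda'$ of rank $8$, in which all products are divisible by $\varpi$. Near a general point of $\hat\E$, with local equation $\epsilon$,
\begin{equation}\label{e:local}
z=z'+\epsilon^{1/4}u\,\delta .
\end{equation}
Here $\delta\in\Lambda'$ is a root, $u$ is a holomorphic unit, and $z'$ is holomorphic with values in $\delta^\perp$.
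\end{proposition}
\begin{proof}
\emph{The vanishing period.} Near a general point of $\E$, the sixfold $S_Q$ is locally given by $w^4=\epsilon-\sum_1^6t_j^2$, with $\partial_{00}\epsilon=-1$. Its vanishing lattice is $\mathsf A_3$. This lattice is generated by the $\sigma$-translates of the sphere made of two adjacent sheets over the real ball $\sum t_j^2\le\epsilon$. Let $\gamma_0\in E$ be the component of this sphere. Then $\int_{\gamma_0}w^{-3}dx$ is $\epsilon^{9/4}$ times a unit, so $p_{\gamma_0}$ is $\epsilon^{1/4}$ times a unit.

\emph{The other local solutions.} The solution $p_{\gamma_0}$ maps $\mathcal S$ onto the simple module $\OO[\epsilon^{-1}]\epsilon^{1/4}$. The characteristic cycle of the latter is the zero section plus the conormal bundle of $\E$. By Lemma \ref{l:char} the kernel has its characteristic variety in the zero section, so it is locally isomorphic to $\OO^7$ \cite[Ch.~2]{HTT}. The operator $\epsilon\partial_\epsilon-\frac14$ is bijective on holomorphic germs, so $\operatorname{Ext}^1_\DD(\OO[\epsilon^{-1}]\epsilon^{1/4},\OO)=0$. Hence $\Sol$ is spanned by $p_{\gamma_0}$ and seven solutions holomorphic across $\E$.

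\emph{Monodromy of the sixfolds.} Embed $J\times\C$ in $\PP^{28}$ by $(x,t)\mapsto[1:x:x\otimes x:t]$. Then $S_Q$ is the preimage of the hyperplane $t+Q(1,x)=0$ in the cyclic cover $t=N(x)+w^4$ of $J\times\C$. Choose a Whitney stratification of the closure of $J\times\C$ whose affine strata are the branch locus and its complement. By Thom's isotopy lemma, the $S_Q$ form a topological fibre bundle over the set $U\subset\QQ\setminus\E$ of hyperplanes transverse to all strata.

The dual variety of the branch locus is the hypersurface $\E$. By biduality, it is not contained in the dual of any other stratum. So near a general point of $\E$ the family is trivial outside a small ball around the singular point. The local monodromy $T$ therefore changes each integral class by an element of the vanishing lattice.

The intersection form gives an invariant Hermitian form on $E$, which we scale so that $\gamma_0$ has norm $2$. This is possible since $\mathsf A_3$ is definite. Then $T$ is unitary, $(T-1)E\subset\C\gamma_0$, and $T\gamma_0=i\gamma_0$. Thus
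\[
T\gamma=\gamma+\tfrac12(i-1)\ip\gamma{\gamma_0}\gamma_0 .
\]
If $\gamma$ is the component of an integral class, then $T\gamma-\gamma\in\Z[i]\gamma_0$. So $\ip\gamma{\gamma_0}$ is divisible by $\varpi$.

\emph{Comparison.} Let $E'\subset E$ be the span of the $\pi_1(U)$-orbit of $\gamma_0$, and consider $p:E'\to\Sol$. The group $\Gamma_0$ is generated by $-1$ and the image of $\pi_1(U)$, so $p(E')$ is invariant. All local monodromies act trivially on $\Sol/p(E')$. They generate $\Gamma_0$, which contains $-1$, so $p$ is onto.

The kernel of $p$ is invariant and contains no translate of $\gamma_0$. By the formula for $T$, it lies in the radical of $E'$. Conversely, the image of the radical is fixed by all local monodromies, hence by $-1$, and so is zero.

The form therefore descends to a nondegenerate form on $\Sol$, and the translates of $\gamma_0$ generate a lattice there. Transfer both to $\Sol^*$ by the antilinear isomorphism that the form defines. The vector $\delta$ is characterized by $\ip z\delta=s^{-1/2}p_{\gamma_0}$.
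\end{proof}

We call the $\Gamma_0$-translates of $\delta$, and their multiples by units, \emph{vanishing roots}. The local monodromy in \eqref{e:local} is $s_\delta$.

\begin{lemma}\label{l:submersion}
At a general point of $\hat\E$, the restriction of $z'$ to $\hat\E$ is a submersion to $\delta^\perp$. Consequently $z$ is a submersion on the local cover defined by $\epsilon^{1/4}$.
\end{lemma}
\begin{proof}
Let $\Theta$ be the pull-back by $z$ of a constant volume form on $\Sol^*$. Since $K_\LL=\OO(-8)$, the cone $\hat\LL$ has an invariant volume form of degree $8$. Let $\theta$ be its contraction with a basis of $\h$. By Theorem \ref{t:heat}, $\Theta=\varphi\theta$ with $\varphi$ nowhere zero on $\hat\LL^\circ$.

The function $\varphi^4$ is single valued. It is meromorphic by \eqref{e:local}, and homogeneous of degree $4(-4-8)=-48$. Its divisor is supported on $\hat\E$, so it is a constant times $\Delta^{-3}$. By Lemma \ref{l:strata}(a), $\theta$ is nonzero at a general point of $\hat\E$. Hence $\epsilon^{3/4}\Theta$ is nonzero there. By \eqref{e:local}, this says that $d\epsilon$ and the differentials of the seven components of $z'$ are independent.
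\end{proof}

\begin{lemma}\label{l:good}
At a point of type (b), the two branches of $\E$ have orthogonal vanishing roots $\delta,\delta'$. At a point of type (c), the local monodromy group is generated by $s_\delta$ and $s_{\delta''}$, for vanishing roots with $|\ip\delta{\delta''}|^2=2$. Near every good point, $z$ extends holomorphically to a finite normal branched cover.
\end{lemma}
\begin{proof}
In case (b) the two vanishing lattices are supported in disjoint balls. In case (c), $S_Q$ acquires the singularity $\mathsf E_6$. The $i$-eigenspace of its vanishing homology is a definite plane spanned by two vanishing roots, whose tetraflections satisfy the braid relation. They are distinct, so they do not commute. Thus $|\ip\delta{\delta''}|^2$ is nonzero, even and less than $4$.

In all three cases the local monodromy group is finite. On the corresponding finite normal cover, $z$ is single valued, and by \eqref{e:local} it is holomorphic outside codimension two. So it extends.
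\end{proof}

\subsection{Restriction to $\E$}
Fix the vanishing root $\delta$ at a general point of $\LL_y$.

\begin{proposition}\label{p:kondo}
There is an isometry $\Lambda'\cong\Lambda$ under which $\Lambda\cap\delta^\perp=K$ and the following hold.
\begin{enumerate}
\item On the locus of $\hat\LL_y$ where $F_B$ is smooth, $z$ is a nonzero constant times $s^{-1/2}\Pi(F_B)$.
\item The root $\delta'$ is nodal.
\item The group $\Gamma_0$ contains the stabilizer of $\C\delta$ in $\Gamma$, and this stabilizer maps onto $\Gamma_K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the restriction to $\hat\LL_y$ of a component of $z'$. Use the chart of Lagrangians that are graphs over $(x_0,\xi)$. In it, $\LL_y$ is the coordinate subspace with coordinates $B$. So the restriction satisfies the heat equations in $B$. It is also annihilated by the Lie algebra of $P$.

By Subsection \ref{ss:E}, it therefore has the form $s^{-1/2}\zeta(F_B)$, where $\zeta$ is $\mathrm{SL}_3$-invariant and homogeneous of degree $-3/4$. These conditions and the heat equations form the tautological system of plane quartics in the sense of \cite{LSY}. Its symbols at $F$ define a quotient of the ring $\bigoplus_k\C[v]_{4k}$ by the elements $v_i\,\partial F/\partial v_j$. This is the part of the Jacobian ring of $F$ in degrees divisible by $4$, which has dimension $1+6$ for smooth $F$. So the system has at most seven independent solutions.

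The seven components of $\Pi$ are solutions, by differentiation under the integral sign, and they are independent by (K1). The seven components of $z'$ are independent on $\hat\LL_y$, by Lemma \ref{l:submersion} and $H$-invariance. Hence there is a linear isomorphism $\delta^\perp\cong K_\C$ under which $z=s^{-1/2}\Pi(F_B)$.

The divisor $\E$ is smooth along the locus where $F_B$ is smooth. Push loops in this locus off $\E$. By (K1), every element of $\Gamma_K$ is then the restriction of an element of $\Gamma_0$ preserving $\C\delta$. As $\Gamma_K$ acts irreducibly, the two Hermitian forms on $\delta^\perp$ are proportional.

The monodromy around $D_n$ is $s_{\delta'}$, so by (K3) the root $\delta'$ is proportional to a nodal root of $K$. Rescale the isomorphism so that they are equal. It is then an isometry. The lattice $\Lambda'$ contains the $\Gamma_K$-orbit of $\delta'$, and hence contains $K$. Since $|\ip{\delta''}\delta|^2=2$, Lemma \ref{l:glue} applies and identifies $\Lambda'$ with $\Lambda$.

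Finally, an element of $\Gamma$ preserving $\C\delta$ restricts to an element of $\Gamma_K$. So it differs from an element of $\Gamma_0$ by a power of $s_\delta$.
\end{proof}

\subsection{The periods lie in the ball}

\begin{proposition}\label{p:ball}
We have $\ip zz<0$ on $\hat\LL^\circ$ and over all good points of $\E$.
\end{proposition}
\begin{proof}
By Lemma \ref{l:good}, the function $\ip zz$ is continuous at good points. On $\hat\LL_y$ it is a negative constant times
\[
|s|^{-1}\int_{\PP^2}|F_B|^{-3/2}
\]
wherever $F_B$ is smooth. This quantity is locally bounded away from zero in the chart, which settles cases (a) and (b). For case (c), use \eqref{e:Bt} with $s=t$. The region $|c|^2\le|t|$ of $\PP^2$ has volume comparable to $|t|$, and $F_{B_t}$ is bounded on it uniformly in $t$. So the quantity again stays away from zero.

Now let $L_0\in\LL^\circ$. A general complete intersection surface $\Sigma\subset\LL$ through $L_0$ meets $\E$ only in good points. The set
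\[
\Sigma_+=\{L\in\Sigma\setminus\E:\ip zz\ge0\}
\]
is therefore a compact subset of the affine variety $\Sigma\setminus\E\subset\C^m$.

Let $L\in\Sigma_+$. The form has signature $(7,1)$, so $z(L)$ is orthogonal to some $e\neq0$ with $\ip ee\le0$. The hyperplane $e^\perp$ is positive semidefinite. Hence the analytic germ $\{\ip ze=0\}\cap\Sigma$ at $L$, which has positive dimension, lies in $\Sigma_+$. Take for $L$ a point where the Euclidean norm of $\C^m$ is maximal on $\Sigma_+$. This contradicts the maximum principle. So $\Sigma_+$ is empty.
\end{proof}

If $\phi\in M_{2d}(\Gamma)$, then $\phi\circ z$ is single valued and holomorphic outside codimension three on $\hat\LL$. It extends to an element of $R_d$. Since $z$ is open, we obtain an injection $z^*:M(\Gamma)\to R$.

\subsection{Finiteness}

\begin{proposition}\label{p:finite}
The ring $R$ is finite over $M(\Gamma)$.
\end{proposition}
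\begin{proof}
Let $\ell\in\hat\LL$ be a common zero of the pull-backs of all forms of positive weight, and let $r\in R_d$ with $d>0$. By Hilbert's finiteness criterion, it suffices to show that $r(\ell)=0$. The forms have no common zero on $\hat\B$. So $\ell\in\hat\E$, and we may assume $\ell\in\hat\LL_y$.

By Lemma \ref{l:good} and Propositions \ref{p:kondo} and \ref{p:ball}, $z$ induces a holomorphic map $\bar z$ from the good points of $\hat\LL_y$ to $\hat\B_K/\Gamma_K$. The good points exhaust $\hat\LL_y$ up to codimension two. So forms for $\Gamma_K$ pull back to $P$-invariant sections on $\LL_y$.

Choose $m\geq1$ and a nonzero $\phi\in M_{2dm}(\Gamma_K)$. The quotient $r^m/\bar z^*\phi$ is a $P$-invariant rational function on $\LL_y$. It is thus a rational function on the moduli space of quartics, and by (K1) on $\B_K/\Gamma_K$. Hence $r^m=\bar z^*\rho$ on $\hat\LL_y$, for a meromorphic automorphic form $\rho$.

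By (K1), (K3) and \eqref{e:Bt}, the image of the good points is Zariski dense in every prime divisor of $\B_K/\Gamma_K$. As $r$ is holomorphic, $\rho$ has no polar divisor. So $\rho\in M(\Gamma_K)$.

The forms of positive weight for $\Gamma$ have no common zero on $\B$ or at its cusps. Every cusp of $\B_K$ is a cusp of $\B$, so their restrictions have no common zero on $\Proj M(\Gamma_K)$. Therefore $M(\Gamma_K)$ is finite over $M(\Gamma)$, and $\rho$ satisfies a monic equation whose other coefficients are restrictions of forms of positive weight. Pull this equation back to $\hat\LL_y$ and evaluate at $\ell$. We get $r(\ell)=0$.
\end{proof}

\subsection{The period map has degree one}
Put $\MM=\Proj R$, a normal projective variety. We have a finite surjection $\pi:\MM\to\Proj M(\Gamma)$. Let $\MM'=\pi^{-1}(\B/\Gamma)$. Its complement in $\MM$ is finite.

\begin{lemma}\label{l:cover}
We have $\MM'=\B/\Gamma'$, through the map $z$, for a subgroup $\Gamma'\subset\Gamma$ of finite index containing $\Gamma_0$.
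\end{lemma}
\begin{proof}
Let $\tilde\MM$ be the normalization of $\MM'\times_{\B/\Gamma}\B$. It is finite over $\B$, and $\tilde\MM/\Gamma=\MM'$.

Outside a subset of codimension two, each point $m\in\MM'$ is the image of a point of $\LL^\circ$ or of a general point of $\E$. There $z$ is a submersion, by Theorem \ref{t:heat} or, on the fourfold cover, by Lemma \ref{l:submersion}. A local section of $z$ gives a local section of $\tilde\MM\to\B$ through a point above $m$. Since $\tilde\MM$ is normal, it is unramified over $\B$ at that point. By $\Gamma$-invariance it is unramified at all points above $m$.

By purity of the branch locus, $\tilde\MM\to\B$ is a covering. It is trivial because $\B$ is simply connected. Let $\Gamma'$ be the stabilizer of the sheet that contains the graph of $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The divisor $\{\Delta=0\}\subset\MM$ is ample and irreducible. By \eqref{e:local}, its preimage in $\B$ is the union of the $\Gamma'$-translates of the mirror of $\delta$.

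We claim that every root $\delta_1$ lies in $\Gamma'\delta$. The closure in $\MM$ of the image of its mirror has dimension six. It meets $\{\Delta=0\}$ in dimension at least five, and hence meets it inside $\MM'$. After moving $\delta_1$ by $\Gamma'$, we may assume that the mirrors of $\delta_1$ and $\delta$ meet in $\B$. If the two roots are proportional we are done. Otherwise they span a positive definite plane, so $|\ip{\delta_1}\delta|^2$ is $0$ or $2$.

Normalize $\delta''$ so that $\ip{\delta''}\delta=\varpi$, and let $D\cong D_4$ be the span of $\delta$ and $\delta''$. All roots of $D$ are vanishing roots, by Subsection \ref{ss:lattice}. The vector
\[
r=(1-i)\delta''-\delta
\]
is a root orthogonal to $\delta$. It is hyperelliptic, because $\ip rK=(1-i)\ip{\delta''}K\subset2\Z[i]$. We now use (K2) and Proposition \ref{p:kondo}(3).
\begin{itemize}
\item If $\delta_1\perp\delta$, then $\delta_1$ is a root of $K$. It is $\Gamma_0$-equivalent to $\delta'$ or to $r$, and both are vanishing roots.
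\item If $|\ip{\delta_1}\delta|^2=2$, the same formula gives a hyperelliptic root in the span of $\delta$ and $\delta_1$. Move it to $r$ by an element of the stabilizer of $\C\delta$. This moves $\delta_1$ into $\Lambda\cap D_\C$, which equals $D$ since $D=\varpi D^*$.
\end{itemize}
This proves the claim. So $\Gamma'$ is transitive on roots and contains the stabilizer of one. Hence $\Gamma'=\Gamma$, and $\pi$ is birational.

The element $-1\in\Sp_6$ acts on $\bigwedge^7V$ by $-1$, so $R_d=0$ for odd $d$. The scalars in $\Gamma$ are the fourth roots of unity, so $M_k(\Gamma)\ne0$ for all large $k$ divisible by $4$. Thus the fraction field of $M(\Gamma)$ contains a homogeneous element of weight $4$, that is, of degree $2$. The degree zero parts of the two fraction fields agree, so the fields themselves agree. Since $R$ is finite over the normal ring $M(\Gamma)$, the two rings are equal. This proves (1).

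On the affine variety $\LL^\circ$ all stabilizers are finite, so all orbits are closed. Hence $\LL^\circ/H$ is the open set $\{\Delta\ne0\}\subset\MM$. This set lies in $\MM'$, and by the claim it equals $\B^\circ/\Gamma$. This proves (2). Statement (3) follows from (2) and \eqref{e:local}.
\end{proof}

\section{Further discussion}\label{s:disc}

\subsection{Consequences on both sides}

\begin{corollary}\label{c:ufd}
The ring $M(\Gamma)$ is factorial. The irreducible $\mathsf F_4$-invariant second order PDEs correspond bijectively to the irreducible hypersurfaces of $\B/\Gamma$.
\end{corollary}
\begin{proof}
The homogeneous coordinate ring of $\LL$ is factorial. The group $H$ is connected and has no nontrivial characters, so the prime factors of an invariant are invariant. Hence $R$ is factorial. Its homogeneous primes correspond both to the irreducible invariant hypersurfaces of $\LL$ and to the prime divisors of $\MM$. The boundary of $\B/\Gamma$ in $\MM$ is finite.
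\end{proof}

The computation in \cite{AGMM} now says that $M_4(\Gamma)=0$ and $\dim M_8(\Gamma)=1$. Their lowest degree equation is the automorphic form of weight $8$.

The weight in Theorem \ref{t:main}(3) can be checked independently. The real lattice underlying $\Lambda\oplus D_4$ is $\mathrm{II}_{18,2}(2_{\mathrm{II}}^{+10})$, which carries a reflective Borcherds product of weight $8$ \cite{Sch}. Its quasi-pullback to $\Lambda$ has weight $8+24=32$ and vanishes to order four on each mirror of $\B$. So The's equation is the restriction of a Borcherds product.

\subsection{The types $\mathsf E$}
For $\mathsf E_6$, $\mathsf E_7$ and $\mathsf E_8$ we have proved only the local Theorem \ref{t:heat}, and we do not determine $R$. For $\mathsf E_6$, the numbers $1,20,1$ in its proof are the primitive Hodge numbers of a double EPW sextic in degree two. For $\mathsf E_7$ and $\mathsf E_8$, the table suggests variations of Hodge structure of Calabi--Yau type, of weights three and five. We leave this as a question.

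\section{Explicit invariant PDEs}\label{s:pde}
Use the Darboux coordinates of \cite[\S6]{AGMM} adapted to the splitting of $V$ in Subsection \ref{ss:coord}. A Hessian $(u_{ij})_{0\le i,j\le6}$ corresponds to $Q=-\frac12\sum u_{ij}x_ix_j$. Each $\mu\in\Lambda$ is an integral combination of vanishing cycles. Up to a common constant, $\ip z\mu$ on the section $s=1$ is the period
\[
p_\mu(u_{ij})=\int_\mu\Big(\det x-\tfrac12\sum_{i,j}u_{ij}x_ix_j\Big)^{-11/4}\Big|_{x_0=1}dx_1\cdots dx_6 ,
\]
where $x_1,\dots,x_6$ are linear coordinates on the symmetric matrix $x$.

\begin{corollary}\label{c:series}
Let $d\ge8$ be even. For every nonzero $\lambda\in\Lambda$ with $\ip\lambda\lambda\le0$, the series
\[
P_{\lambda,d}=\sum_{\mu\in\Gamma\lambda}p_\mu(u_{ij})^{-2d}
\]
converges off $\E$ to a polynomial of degree $d$ in the minors of $(u_{ij})$. Every $\mathsf F_4$-invariant second order PDE of degree $d$ has the form $\sum_jc_jP_{\lambda_j,d}=0$, with a finite sum, and such equations exist.
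\end{corollary}
\begin{proof}
By Theorem \ref{t:main}, it suffices to show that the series $\sum\ip z\mu^{-k}$ span $M_k(\Gamma)\neq0$ for $k=2d$. This is the standard theory of Poincar\'e and Eisenstein series, which on the $7$-ball converge for $k>14$. For isotropic $\lambda$, the series is nonzero at the cusp $\lambda$, since $4\mid k$, and vanishes at the other cusps. For $\lambda$ of negative norm it is a cusp form, and the Petersson product with it is a nonzero multiple of evaluation at $\lambda$. Such $\lambda$ are dense in $\B$, so these series span the cusp forms.
\end{proof}

Vectors of positive norm give equations too. By Corollary \ref{c:ufd}, for each $\lambda\in\Lambda$ with $\ip\lambda\lambda>0$, the vanishing of one of the periods $p_\mu$, $\mu\in\Gamma\lambda$, defines an irreducible algebraic invariant PDE. The roots give The's equation, and the other primitive vectors give infinitely many more. By \cite[\S5.1]{AGMM}, each of these equations has $\mathfrak f_4$ as its full algebra of local contact symmetries.

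\end{document}
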